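\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,geometry}
\title{Ordinary reductions of elliptic curves: reality, heights and Frobenius fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}

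\begin{document}

\begin{abstract}
Let $E_{/\Q}$ be an elliptic curve without complex multiplication, with discriminant $\Delta_E$, and let $K$ be an imaginary quadratic field. Lang and Trotter predicted that $K$ is the Frobenius field of $E$ at infinitely many primes. We prove unconditionally that there are $\gg \log x/\log\log x$ such primes up to $x$ whenever $\Delta_E<0$ and $K=\Q(\sqrt{\Delta_E})$, and whenever $K=\Q(\sqrt{-3})$ and $j(E)$ is not a $3$-adic cube. The same bound holds in several other families, which include the curves of conductor $11$ with every $K$. For an explicit class of curves of positive density, we also show that a positive proportion of all maximal imaginary quadratic orders are endomorphism rings of ordinary reductions of $E$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent
The subject of this paper is the endomorphism rings of the ordinary reductions of a fixed elliptic curve, as studied in \cite{LT}, \cite{DJ}, \cite{Za}, \cite{Ch}, \cite{Wa}.

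\subsection{Frobenius Fields}
Throughout, $E_{/\Q}$ is an elliptic curve without complex multiplication (CM), $j_E$ is its $j$-invariant, and $\Delta_E$ is the discriminant of a Weierstrass model. At a prime $p$ of good ordinary reduction, the ring $\End(E_p)$ is an order in the \textbf{Frobenius field} $\Q(\sqrt{a_p^2-4p})$. For an imaginary quadratic field $K$, let $\pi_{E,K}(x)$ be the number of ordinary primes $p\le x$ with Frobenius field $K$. Lang and Trotter \cite{LT} conjectured that
\[ \pi_{E,K}(x)\sim C_{E,K}\frac{\sqrt{x}}{\log x}\]
with $C_{E,K}>0$. Upper bounds have received much attention: see \cite{Zy}, \cite{TZ}. In the other direction there is the following result.

\begin{thm}[Charles \cite{Ch}]
\label{CHARLES}
For every $K$, there are infinitely many primes at which $E$ either has Frobenius field $K$ or is supersingular.
\end{thm}

\begin{remark}
Here is how Theorem \ref{CHARLES} fits with other work.
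\begin{itemize}
\item[a)] By Elkies \cite{El87}, every $E_{/\Q}$ has infinitely many supersingular primes. So Theorem \ref{CHARLES} leaves open whether $\pi_{E,K}(x)$ is unbounded.
\item[b)] Under hypotheses on $E$ and $K$, Wang \cite[Thm.~1.1]{Wa} shows that either $\pi_{E,K}(x)\gg \log x/(\log\log x)^3$, or $K$ embeds in the endomorphism algebra of infinitely many supersingular reductions. As is noted in \cite{DJ} and again in \cite{Wa}, no lower bound for $\pi_{E,K}(x)$ was known for even one pair $(E,K)$.
\item[c)] One may instead let $K$ vary and ask that $\End(E_p)$ be a maximal order. David and Jim\'enez Urroz \cite{DJ} study, on average over $E$, the stronger condition that $a_p^2-4p$ be squarefree. For a fixed $E$, Zarhin \cite{Za} controls the discriminant of $\End(E_p)$ at any finite set of primes. We know of no earlier proof, for any non-CM curve, that $\End(E_p)$ is maximal at infinitely many ordinary primes.
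\end{itemize}
\end{remark}

\subsection{The Main Results}
Write $D_K$ for the discriminant of $K$.

\begin{thm}
\label{MAIN1}
For all sufficiently large $x$ we have
\[ \pi_{E,K}(x)\gg_{E,K}\frac{\log x}{\log\log x} \]
in each of the following cases.
\begin{itemize}
\item[a)] $\Delta_E<0$ and $K=\Q(\sqrt{\Delta_E})$.
\item[b)] $K=\Q(\sqrt{-3})$ and $j_E$ is not a cube in $\Q_3$.
\item[c)] $\Delta_E>0$, and $2$ is unramified in both $\Q(\sqrt{\Delta_E})$ and $\Q(\sqrt{\Delta_ED_K})$.
\item[d)] $\Delta_E<0$, and $2$ is ramified in both $\Q(\sqrt{\Delta_E})$ and $\Q(\sqrt{\Delta_ED_K})$.
\item[e)] $E$ has a rational isogeny of prime degree $\ell$, and $\ell$ splits in $K$.
\item[f)] $E$ is $\Q$-isogenous to a curve with a rational cyclic isogeny of degree $9$ or $25$, and $K$ is arbitrary.
\end{itemize}
\end{thm}

\noindent
By part a), every non-CM elliptic curve over $\Q$ with connected real locus has a Frobenius field that occurs infinitely often. Part c) applies to the curve $y^2+y=x^3-x$ of discriminant $37$ and every $K$ of odd discriminant. Part f) applies to the curves of conductor $11$ and every $K$.

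\begin{thm}
\label{MAIN2}
Suppose that one of the following holds:
\begin{itemize}
\item[(i)] $\Delta_E>0$ and $2$ is unramified in $\Q(\sqrt{\Delta_E})$;
\item[(ii)] $\Delta_E<0$ and $2$ is ramified in $\Q(\sqrt{\Delta_E})$;
\item[(iii)] $E$ has a rational isogeny of prime degree.
\end{itemize}
Then:
\begin{itemize}
\item[a)] The imaginary quadratic fields $K$ such that $\OO_K\cong\End(E_p)$ for some ordinary prime $p$ have positive lower density when ordered by $|D_K|$.
\item[b)] For large $x$, the number of ordinary primes $p\le x$ for which $\End(E_p)$ is a maximal order is $\gg_E(\log x/\log\log x)^2$.
\end{itemize}
\end{thm}

\noindent
These bounds are far below the conjectured orders of magnitude, and we do not prove that $\pi_{E,K}(x)$ is unbounded for every pair $(E,K)$.

\subsection{Passage to Covers of the $j$-Line}
Both theorems follow from a single criterion. For an imaginary quadratic discriminant $D$, let $\OO(D)$ be the order of discriminant $D$, and let $\JJ_D$ be the set of $j$-invariants of complex elliptic curves with endomorphism ring $\OO(D)$. We say that $D$ is \textbf{attained} if $\End(E_p)\cong\OO(D)$ for some prime $p$ of good ordinary reduction.

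A \textbf{pointed cover} consists of a smooth, projective, geometrically integral curve $X_{/\Q}$, a finite $\Q$-morphism $\pi:X\ra X(1)=\PP^1$, and a point $P\in X(\Q)$ above $j_E$ at which $\pi$ is unramified. We say that $D$ is \textbf{complex} for $X$ if there is a point $Q\in X(\Qb)$ with
\[ \pi(Q)\in\JJ_D \quad\text{and}\quad \sqrt{D}\in\Q(Q). \]
No discriminant is complex for $X(1)$ itself, because a singular modulus always has a real conjugate.

\begin{thm}
\label{CRITERION}
Let $(X,\pi,P)$ be a pointed cover.
\begin{itemize}
\item[a)] Fix $K$. The number of $f\le T$ such that $f^2D_K$ is complex for $X$ but not attained is $O(T\log\log T/\log T)$.
\item[b)] The number of fundamental discriminants $D$ with $|D|\le Y$ that are complex for $X$ but not attained is $o(Y)$.
\end{itemize}
\end{thm}

\noindent
The proof of the main results has four steps.

\medskip\noindent
Step 1: Singular moduli have large height. So the elements of $\JJ_D$ must be close to $j_E$ at some places of $\Q$, by a total amount $\gg\#\JJ_D\cdot\log|D|$. Comparing such a global quantity with local terms, for most members of a family, is the method of Charles \cite{Ch}.

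\medskip\noindent
Step 2: The method of \cite{Ch} disposes of any finite set of places. We must dispose of all the supersingular primes together, including extremely large ones. This is where we use that $D$ is complex. At a supersingular prime $p$ outside a fixed finite set, the singular moduli that contribute to Step 1 are then not $\Q_p$-rational, so they come in conjugate pairs.

\medskip\noindent
Step 3: Two singular moduli of small discriminant cannot be very close at a supersingular prime. We count the close ones using Gross's theorem on canonical liftings \cite{Gr} and commutator estimates of the kind found in \cite{GZ} and \cite{Ka}. Once single points are ruled out, the counts are summable over all supersingular primes, and their sum is too small to account for Step 1. So an ordinary prime must contribute.

\medskip\noindent
Step 4: We construct covers with many complex discriminants, by examining how complex conjugation acts on their CM fibers.

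\subsection{Contents}
Section 2 collects facts about ring class fields and singular moduli. Section 3 proves the height inequality of Step 1, and Section 4 contains the local counts. Theorem \ref{CRITERION} is proved in Section 5. In Section 6 we construct the covers and deduce Theorems \ref{MAIN1} and \ref{MAIN2}.

Implied constants may depend on $E$, on the pointed cover, and on $K$ when $K$ is fixed. They never depend on $p$, $n$, $T$ or $Y$.

\section{Ring Class Fields and Singular Moduli}

\subsection{Ring class fields}
We view $\Qb$ inside $\C$. Let $D=f^2D_K$, let $h_D=\#\JJ_D$ be the class number, and put $j_D\coloneqq j(\C/\OO(D))\in\R$. The set $\JJ_D$ is a single Galois orbit of algebraic integers. Put
\[ \Q(f)\coloneqq\Q(j_D),\qquad K(f)\coloneqq K(j_D). \]
Then $\Q(f)=K(f)\cap\R$ has index $2$ in $K(f)$. The ring class field $K(f)$ is the abelian extension of $K$ corresponding to the group of ideles $K^\times\C^\times(\OO(D)\otimes\widehat{\Z})^\times$. It is unramified over $K$ outside $f$, and $K(f)\subset K(f')$ when $f\mid f'$. We have
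\begin{equation}
\label{CLASSNO}
h_D=[K(f):K]=\frac{h_{D_K}\,f}{[\OO_K^\times:\OO(D)^\times]}\prod_{\ell\mid f}\left(1-\left(\frac{D_K}{\ell}\right)\frac1\ell\right).
\end{equation}
For all of this see \cite{Cox}. We need three further results.

\begin{thm}
\label{RCF}
\leavevmode
\begin{itemize}
\item[a)] \emph{(Bruckner \cite[Thm.~9.18]{Cox})} Let $L/K$ be finite abelian, with $L/\Q$ Galois and complex conjugation acting on $\Gal(L/K)$ by inversion. Then $L\subset K(f)$ for some $f$.
\item[b)] \emph{(Parish \cite{Par}; see also \cite[\S 6.5]{Cl})} If $D<-4$ and $A_{/K(f)}$ is an elliptic curve with $j$-invariant $j_D$, then $K(f)(A[2])=K(2f)$.
\item[c)] \emph{(\cite[Thm.~12.13]{Cox})} If $3\mid D$ and $D<-3$, then $K(j_D^{1/3})=K(3f)$, where $j_D^{1/3}$ is the real cube root.
\end{itemize}
\end{thm}

\begin{lemma}
\label{GENUS}
If $d\equiv1\pmod 4$ is a squarefree divisor of $D$, of either sign, then $\sqrt d\in K(f)$. If $16\mid D$, then $\sqrt{-1}\in K(f)$.
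\end{lemma}
\begin{proof}
If $\ell\mid D$ is odd, the norm of a unit of $\OO(D)\otimes\Z_\ell$ is a square modulo $\ell$. If $16\mid D$, the norm of a unit of $\OO(D)\otimes\Z_2$ is $1$ modulo $4$. So the idele class characters of $K(\sqrt d)/K$ and of $K(\sqrt{-1})/K$, respectively, are trivial on $(\OO(D)\otimes\widehat\Z)^\times$.
\end{proof}

\subsection{Reduction of singular moduli}

\begin{thm}[Deuring {\cite[Ch.~13, Thms.~12 and 14]{La}}]
\label{DEURING}
Fix a place of $\Qb$ above $p$.
\begin{itemize}
\item[a)] Let $t\in\JJ_D$. If $p$ does not split in $K$, the reduction of $t$ is supersingular. If $p$ splits in $K$, it is the $j$-invariant of an ordinary curve, whose endomorphism ring is the order in $K$ with conductor the prime-to-$p$ part of $f$.
\item[b)] The $j$-invariant of an elliptic curve over $\overline{\F}_p$ with endomorphism ring $\OO(D)$ is the reduction of an element of $\JJ_D$.
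\end{itemize}
\end{thm}

\noindent
Let $\Sigma$ be the set of primes at which $j_E$ is integral and reduces to a supersingular $j$-invariant. By work of Elkies and Murty \cite{El91} we have
\begin{equation}
\label{ELKIES}
\#\{p\in\Sigma: p\le x\}\ll x^{3/4},\qquad\text{and hence}\qquad\sum_{p\in\Sigma}\frac{\log p}{p}<\infty.
\end{equation}

\subsection{Heights and class numbers}
Let $\hgt$ denote the absolute logarithmic Weil height. There is an absolute constant $c_0>0$ such that
\begin{equation}
\label{LOWER}
\hgt(j_D)+1\ge c_0\log|D|
\end{equation}
for all $D$. This rests on work of Colmez and of Nakkajima and Taguchi: see \cite[\S 4]{BHK}.

We work with two families of singular moduli:
\[ \JJ(K,T)\coloneqq\bigcup_{f\le T}\JJ_{f^2D_K},\qquad \JJ^*(Y)\coloneqq\bigcup_{\substack{|D|\le Y\\ D\text{ fundamental}}}\JJ_D. \]

\begin{lemma}
\label{SIZES}
Let $T,Y\ge2$.
\begin{itemize}
\item[a)] We have $\#\JJ(K,T)\ll T^2$ and $\sum_{t\in\JJ(K,T)}\hgt(t)\ll T^2\log T$.
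\item[b)] We have $\#\JJ^*(Y)\ll Y^{3/2}$ and $\sum_{t\in\JJ^*(Y)}\hgt(t)\ll Y^{3/2}\log Y$.
\end{itemize}
\end{lemma}
\begin{proof}
a) By (\ref{CLASSNO}) we have $h_{f^2D_K}\ll\sum_{d\mid f}d$, which gives the first bound. The isogeny $\C/\OO(f^2D_K)\ra\C/\OO_K$ has degree $f$. An isogeny of degree $f$ changes the height of the $j$-invariant by at most $12\log f+O(1)$ \cite[Thm.~1.1]{Paz}, which gives the second bound.

b) The elements $t\in\JJ_D$ correspond to the primitive reduced forms $(a,b,c)$ of discriminant $D$, and $\log^+|t|\ll\sqrt{|D|}/a$. If $|D|\le Y$, then $|b|\le a\le\sqrt Y$ and $3ac\le Y$. So there are at most $Y$ forms for each $a$. Both bounds follow on summing over $a$, since $\sum_{t\in\JJ_D}\hgt(t)=\sum_{t\in\JJ_D}\log^+|t|$.
\end{proof}

\noindent
We also need class numbers to be large. For fixed $K$ and $f\ge3$, formula (\ref{CLASSNO}) gives
\begin{equation}
\label{HLOW}
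h_{f^2D_K}\gg f/\log\log f.
\end{equation}
For fundamental $D$, the values $L(1,\chi_D)$ have a limiting distribution on $(0,\infty)$: see \cite{GS}. By Dirichlet's class number formula it follows that
\begin{equation}
\label{HLOW2}
\lim_{\epsilon\ra0}\ \limsup_{Y\ra\infty}\ \frac1Y\,\#\{D\text{ fundamental}:|D|\le Y,\ h_D<\epsilon\sqrt Y\}=0.
\end{equation}

\subsection{From discriminants to primes}

\begin{lemma}
\label{TOPRIMES}
\leavevmode
\begin{itemize}
\item[a)] If the set of $f$ such that $f^2D_K$ is attained has positive lower density, then $\pi_{E,K}(x)\gg\log x/\log\log x$ for large $x$.
\item[b)] If the attained fundamental discriminants have positive lower density, then for large $x$ there are $\gg(\log x/\log\log x)^2$ ordinary primes $p\le x$ with $\End(E_p)$ maximal.
\end{itemize}
\end{lemma}
\begin{proof}
For each attained $D$, choose an ordinary prime $p_D$ with $\End(E_{p_D})\cong\OO(D)$. Distinct $D$ give distinct primes. Write $j_E=a/b$ in lowest terms. By Theorem \ref{DEURING}b), $p_D$ divides the integer $\prod_{t\in\JJ_D}(a-bt)$, which is nonzero because $E$ has no CM. Hence
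\[ \log p_D\ll h_D(\hgt(j_D)+1). \]

a) There are $\gg T$ attained discriminants $f^2D_K$ with $f\le T$. By Lemma \ref{SIZES}a), the sum of $\log p_D$ over them is $O(T^2\log T)$. So at least half of them have $\log p_D\ll T\log T$. Take $T$ to be a small constant times $\log x/\log\log x$.

b) In the same way, Lemma \ref{SIZES}b) gives $\gg Y$ primes with $\log p_D\ll\sqrt Y\log Y$. Take $\sqrt Y$ to be a small constant times $\log x/\log\log x$.
\end{proof}

\section{A Height Inequality}

\noindent
In Sections 3 through 5 we fix a pointed cover $(X,\pi,P)$. For each prime $p$ we fix an embedding $\Qb\hookrightarrow\Qb_p$, and we normalize $\ord_p$ by $\ord_p(p)=1$. For $t\in\Qb\setminus\{j_E\}$, put
\[ \lambda_p(t)\coloneqq\max(0,\ord_p(t-j_E))\log p,\qquad\lambda_\infty(t)\coloneqq\max(0,-\log|t-j_E|). \]
Let $S$ be any finite set of primes with the following two properties.
\begin{itemize}
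\item It contains $2$, $3$, the primes of bad reduction of $E$, and the primes at which $j_E$ or $j_E-1728$ is not a unit.
\item Over $\Z[1/S]$, the curve $X$ has a smooth projective model $\mathcal X$, and $\pi$ extends to a morphism $\mathcal X\ra\PP^1$ that is \'etale along the section $P$.
\end{itemize}

\begin{prop}
\label{HEIGHT}
There are constants $c,C>0$ such that for every $D$ that is complex for $X$,
\[ (c\log|D|-C)\,h_D\ \le\ \sum_{v\in S\cup\{\infty\}}\ \sum_{t\in\JJ_D}\lambda_v(t)\ +\ \sum_{p\notin S}\ \sum_{\substack{t\in\JJ_D\\ \sqrt D\in\Q_p(t)}}\lambda_p(t). \]
\end{prop}
\begin{proof}
We use the standard properties of local and global heights \cite[Ch.~2]{BG}. Choose local heights $\lambda_{P,v}$ for the divisor $P$ on $X$, defined by the model $\mathcal X$ when $v\notin S\cup\{\infty\}$.

Step 1: The function $\lambda_v$ is a local height for the divisor $(j_E)$ on $\PP^1$, and $\pi^*(j_E)-P$ is effective. Hence $\lambda_{P,v}\le\lambda_v\circ\pi+O(1)$ for $v\in S\cup\{\infty\}$.

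Step 2: Let $p\notin S$ and $Q\in X(\Qb_p)$. If $Q$ and $P$ have different reductions, then $\lambda_{P,p}(Q)=0$. Suppose they have the same reduction. By \'etaleness, the completed local ring of $\mathcal X$ at this $\F_p$-point is $\Z_p[[j-j_E]]$, and the section $P$ is cut out by $j-j_E$. Therefore
\[ \lambda_{P,p}(Q)=\lambda_p(\pi(Q))\qquad\text{and}\qquad\Q_p(Q)=\Q_p(\pi(Q)). \]

Step 3: Let $Q\in X(\Qb)$ satisfy $\pi(Q)\in\JJ_D$ and $\sqrt D\in\Q(Q)$, and let $Q_1,\ldots,Q_N$ be its conjugates. Each field $\Q(Q_i)$ contains $\sqrt D$, and each $t\in\JJ_D$ is the image of exactly $N/h_D$ of the $Q_i$. By Steps 1 and 2, the height
\[ \hgt_P(Q)=\frac1N\sum_{i=1}^N\sum_v\lambda_{P,v}(Q_i) \]
is at most $O(1)$ plus $1/h_D$ times the right side of the asserted inequality.

On the other hand, with $k=\deg\pi+1$, the divisor $kP-\pi^*(\infty)$ is ample. So $k\hgt_P(Q)\ge\hgt(j_D)-O(1)$. Now apply (\ref{LOWER}).
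\end{proof}

\section{Singular Moduli Near $j_E$}

\subsection{The archimedean place}

\begin{prop}
\label{ARCH}
Let $\JJ$ be $\JJ(K,T)$ or $\JJ^*(Y)$, and let $t_\infty\in\JJ$ maximize $\lambda_\infty$. Then $\sum_{t\in\JJ\setminus\{t_\infty\}}\lambda_\infty(t)$ is $O(T^2)$ in the first case and $O(Y^{3/2})$ in the second.
\end{prop}
\begin{proof}
Let $N(\rho)$ be the number of $t\in\JJ$ with $|t-j_E|\le\rho$. The sum equals
\[ \int_0^1\max(N(\rho)-1,0)\,\frac{d\rho}{\rho}. \]
Choose $\tau_0$ in the upper half plane with $j(\tau_0)=j_E$. Since $j_E\ne0,1728$, the function $j$ is a local isomorphism at $\tau_0$. So there is $\rho_0\in(0,1)$ such that every $t$ with $|t-j_E|\le\rho\le\rho_0$ equals $j(\tau)$, where $|\tau-\tau_0|\ll\rho$ and $\operatorname{Im}\tau\gg1$. By Lemma \ref{SIZES}, the range $\rho\ge\rho_0$ contributes an acceptable amount. Assume $\rho\le\rho_0$.

If $t\in\JJ_D$, then $\tau$ is a root of a primitive integral polynomial $aZ^2+bZ+c$ of discriminant $D$, with $0<a=\sqrt{|D|}/(2\operatorname{Im}\tau)\ll\sqrt{|D|}$.

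Case 1: Let $\JJ=\JJ(K,T)$. By Gauss's lemma, the fractional ideal $\OO_K+\tau\OO_K$ has norm $1/a$. If $\tau\ne\tau'$ are two of our points, then $\tau-\tau'$ lies in the product of their ideals, so $|\tau-\tau'|^2\ge1/(aa')\gg T^{-2}$. Thus $N(\rho)\ll1+\rho^2T^2$, and $N(\rho)\le1$ unless $\rho\gg1/T$. The integral is therefore $O(T^2)$.

Case 2: Let $\JJ=\JJ^*(Y)$. We have $b/a=-2\operatorname{Re}\tau$ and $c/a=|\tau|^2$. For each $a$, both $b$ and $c$ thus lie in intervals of length $O(\rho\sqrt Y)$, and $N(\rho)\ll\sqrt Y(1+\rho\sqrt Y)^2$. For two distinct points, one of the two fractions differs by at least $1/(aa')\gg1/Y$. So $N(\rho)\le1$ unless $\rho\gg1/Y$. The integral is $O(\sqrt Y\log Y+Y^{3/2})$.
\end{proof}

\subsection{Supersingular places: deformations}
For the rest of this section, let $p\in\Sigma$.

\begin{lemma}
\label{MODELS}
There is an integer $c_p\ge0$, equal to $0$ if $p\notin S$, with the following property. For every $t\in\Qb$ with $\ord_p(t-j_E)\ge1+c_p$ there is a Weierstrass equation $\EE_t$ over $\overline{\Z}_p$, with unit discriminant and $j$-invariant $t$, such that for all $n\ge1$,
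\[ \ord_p(t-j_E)\ge n+c_p\ \implies\ \EE_t\equiv\EE_{j_E}\pmod{2p^n}. \]
\end{lemma}
\begin{proof}
The equation
\[ y^2+xy=x^3-\frac{36}{t-1728}\,x-\frac1{t-1728} \]
has $j$-invariant $t$ and discriminant $t^2/(t-1728)^3$. If $p\notin S$, we take it as $\EE_t$.

Suppose $p\in S$. Since $j_E$ is $p$-integral, some change of variables over $\Qb_p$ makes the equation for $t=j_E$ integral with unit discriminant. Apply this same change of variables for all $t$. The new coefficients are fixed affine functions of $1/(t-1728)$, so any sufficiently large $c_p$ works.
\end{proof}

\noindent
For a singular modulus $t$, put
\[ n_p(t)\coloneqq\#\{n\ge1:\ord_p(t-j_E)\ge n+c_p\}. \]
The curves $\EE_t$ with $n_p(t)\ge1$ all have the same supersingular reduction $\overline\EE$.

Each argument below involves only finitely many curves, isogenies and torsion points. We take them to be defined over the ring of integers $R$ of a finite extension of the completed maximal unramified extension of $\Q_p$. A bar over a curve or an isogeny denotes reduction to $\overline\F_p$. By rigidity, a homomorphism of elliptic curves over a nonzero quotient of $R$ is determined by its reduction.

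\begin{lemma}
\label{RIGID}
Suppose $n_p(t),n_p(u)\ge1$. Let $A_{/R}$ be an elliptic curve, and let $\varphi:A\ra\EE_t$ and $\psi:A\ra\EE_u$ be isogenies with $\overline\varphi=\overline\psi$. Then $t=u$.
\end{lemma}
\begin{proof}
Put $N\coloneqq\deg\varphi=\deg\psi$ and $\mu\coloneqq\psi\circ\varphi^\vee:\EE_t\ra\EE_u$. Modulo $2p$ the two curves coincide and $\varphi=\psi$, so $\mu\equiv[N]\pmod{2p}$.

Let $z\in\EE_t[N](R)$. Then $\mu(z)$ is a torsion point of the formal group of $\EE_u$ whose parameter lies in $2pR$. The parameter of a nonzero torsion point has valuation at most $1/(p-1)$ \cite[Prop.~IV.3.2, Thm.~IV.6.1]{Si}, which is less than $\ord_p(2p)$. So $\mu(z)=0$. Since $\deg\mu=N^2$, the kernel of $\mu$ on the generic fiber is exactly $\EE_t[N]$. Hence $t=u$.
\end{proof}

\noindent
Now let $A_{/R}$ be an elliptic curve with supersingular reduction and with CM by a maximal order $\OO_K$. Then $B\coloneqq\End(\overline A)\otimes\Z_p$ is the maximal order of the quaternion division algebra over $\Q_p$. Put
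\[ \Lambda_n(A)\coloneqq\End(\overline A)\cap\left(\OO_K\otimes\Z_p+p^{n-1}B\right). \]
We regard this as a Euclidean lattice in which the squared length is the degree.

\begin{thm}[Gross]
\label{GROSS}
Let $n\ge1$.
\begin{itemize}
\item[a)] Every endomorphism of $A$ over $R/p^nR$ reduces to an element of $\Lambda_n(A)$.
\item[b)] The lattice $\Lambda_n(A)$ has covolume $p^{2n-1}/4$.
\item[c)] For $x,y\in\Lambda_n(A)$, the degree of $xy-yx$ is divisible by $p^{2n-1}$.
\end{itemize}
\end{thm}
\begin{proof}
a) Let $\varpi$ be a uniformizer of $K\otimes\Q_p$, and let $W$ be the ring of integers of the completed maximal unramified extension of that field. The formal group of $A$ is the base change to $R$ of the canonical lifting over $W$. By \cite[Prop.~3.3]{Gr}, the endomorphism ring of the canonical lifting modulo $\varpi^m$ is $\OO_K\otimes\Z_p+\varpi^{m-1}B$. The locus over which a given endomorphism lifts is closed, and $W/p^n\ra R/p^n$ is injective. So an endomorphism that lifts to $R/p^n$ already lifts to $W/p^n$, and part a) follows.

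b) The maximal order $\End(\overline A)$ has covolume $p/4$. Since $\OO_K\otimes\Z_p$ is a direct summand of $B$ of rank $2$, the index of $\Lambda_n(A)$ is $p^{2n-2}$.

c) Write $x=a+p^{n-1}r$ and $y=b+p^{n-1}s$, with $a,b\in\OO_K\otimes\Z_p$ and $r,s\in B$. Then
\[ [x,y]=p^{n-1}\left([a,s]+[r,b]+p^{n-1}[r,s]\right). \]
The residue ring of $B$ is the field $\F_{p^2}$. So every commutator lies in the maximal ideal of $B$, whose elements have reduced norm divisible by $p$.
\end{proof}

\subsection{Supersingular places: a fixed field}

\begin{prop}
\label{FIXEDK}
For $p\in\Sigma$ and $n\ge1$, the set $\{t\in\JJ(K,T):n_p(t)\ge n\}$ has either at most one element or $O(T^2/p^{2n-1})$ elements.
\end{prop}
\begin{proof}
Suppose the set has at least two elements. Fix $A_{/R}$ with CM by $\OO_K$. A curve with CM by the order of conductor $f$ is $f$-isogenous to one of the finitely many curves with CM by $\OO_K$. So for each $t$ in the set there is an isogeny $\varphi_t:A\ra\EE_t$ of degree $O(T)$.

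The space $V\coloneqq\Hom(\overline A,\overline\EE)\otimes\Q$ is a right $K$-vector space of dimension $2$. The degree is the quadratic form attached to a positive definite Hermitian form on $V$.

Step 1: If $t\ne u$, then $\overline\varphi_t$ and $\overline\varphi_u$ span different $K$-lines. Otherwise $\overline\varphi_ta=\overline\varphi_ub$ for some nonzero $a,b\in\OO_K$, and Lemma \ref{RIGID} applied to $\varphi_ta$ and $\varphi_ub$ gives $t=u$.

Step 2: We bound below the angle $\theta$ between these two lines. Put $\alpha\coloneqq\overline\varphi_u^{\,\vee}\circ\overline\varphi_t$. Since $\EE_t\equiv\EE_u\pmod{p^n}$, Theorem \ref{GROSS}a) gives $\alpha\in\Lambda_n(A)$. Write $\alpha=\alpha_0+\alpha_1$ with $\alpha_0\in K$ and $\alpha_1$ orthogonal to $K$. By Step 1, $\alpha_1\ne0$.

Let $\OO_K=\Z[\omega]$, and let $\omega'$ be the conjugate of $\omega$. Then $\alpha\omega-\omega\alpha=\alpha_1(\omega-\omega')$, so Theorem \ref{GROSS}c) gives $|D_K|\deg\alpha_1\ge p^{2n-1}$. Composition with $\overline\varphi_u^{\,\vee}$ is a $K$-linear similarity from $V$ to $\End(\overline A)\otimes\Q$, and it carries the line of $\overline\varphi_u$ to $K$. Therefore
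\[ \sin^2\theta=\frac{\deg\alpha_1}{\deg\alpha}\gg\frac{p^{2n-1}}{T^2}. \]

Step 3: The complex lines in $V\otimes\R\cong\C^2$, with the angle as metric, form a round $2$-sphere. A set of at least two points on it with mutual distances at least $\theta_0$ has $O(\theta_0^{-2})$ elements. The result follows from Step 2.
\end{proof}

\subsection{Supersingular places: fundamental discriminants}

\begin{prop}
\label{FUND}
Let $p\in\Sigma$ and $n\ge1$.
\begin{itemize}
\item[a)] The set $\{t\in\JJ^*(Y):n_p(t)\ge n\}$ either lies in a single $\JJ_D$, or has
\[ O\left(\frac{Y}{p^{n-1/2}}+\frac{Y^{3/2}}{p^{2n-1}}\right) \]
elements.
\item[b)] If $D$ is fundamental and $p\ge4|D|$, then at most one $t\in\JJ_D$ has $n_p(t)\ge1$.
\end{itemize}
\end{prop}
\begin{proof}
Let $t\in\JJ_D$ with $D$ fundamental and $n_p(t)\ge1$. Let $x_t\in\End(\overline\EE)$ be the reduction of an endomorphism of $\EE_t$ with square $D$. It has trace $0$ and degree $|D|$.

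Step 1: We claim that each fiber of the map $t\mapsto\Q x_t$ lies in a single $\JJ_D$ and has at most two elements, and that it has only one if $p\nmid D$.

Suppose $\Q x_t=\Q x_u$. Then the two fundamental discriminants agree, and we may choose isomorphisms $\iota_t:\OO_K\ra\End(\EE_t)$ and $\iota_u:\OO_K\ra\End(\EE_u)$ with the same reduction. The actions on the tangent spaces give embeddings $\kappa_t,\kappa_u:\OO_K\ra R$ that agree modulo the maximal ideal. There are only two embeddings of $\OO_K$ in $R$, and they are incongruent if $p\nmid D$. So it suffices to show that $\kappa_t=\kappa_u$ implies $t=u$.

If $\kappa_t=\kappa_u$, then any isogeny $\varphi:\EE_t\ra\EE_u$ is $\OO_K$-linear, as one checks on tangent spaces. So $\overline\varphi$ centralizes $\OO_K$ in $\End(\overline\EE)$, and it is therefore the reduction of $\iota_t(a)$ for some nonzero $a\in\OO_K$. Lemma \ref{RIGID}, with $A=\EE_t$, gives $t=u$.

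Step 2: For trace zero elements $x,y$ we have
\begin{equation}
\label{AREA}
\deg(xy-yx)=4\left(\deg x\deg y-\langle x,y\rangle^2\right),
\end{equation}
which is four times the squared area of the parallelogram they span.

Suppose the set in part a) does not lie in a single $\JJ_D$, and fix an element $t_0$ of it. By Theorem \ref{GROSS}a), all the $x_t$ lie in the trace zero sublattice $\Lambda$ of $\Lambda_n(\EE_{t_0})$. Let $\mu_1\le\mu_2\le\mu_3$ be the successive minima of $\Lambda$. Theorem \ref{GROSS}c) and (\ref{AREA}) give $\mu_1\mu_2\ge p^{n-1/2}/2$. The orthogonal sum $\Z\oplus\Lambda$ lies in $\Lambda_n(\EE_{t_0})$, so Theorem \ref{GROSS}b) gives $\mu_1\mu_2\mu_3\ge p^{2n-1}/4$.

Two of the $x_t$ are linearly independent, so $\mu_2\le\sqrt Y$. The number of vectors in $\Lambda$ of length at most $\sqrt Y$ is thus
\[ \ll\prod_{i=1}^3\left(1+\frac{\sqrt Y}{\mu_i}\right)\ll\frac{Y}{\mu_1\mu_2}+\frac{Y^{3/2}}{\mu_1\mu_2\mu_3}. \]
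Together with Step 1, this proves part a).

Step 3: In part b), suppose there are two such elements $t\ne u$. Since $p\nmid D$, Step 1 shows that $x_t$ and $x_u$ are linearly independent. Put $s\coloneqq2\langle x_t,x_u\rangle\in\Z$. By Theorem \ref{GROSS}c) and (\ref{AREA}), $p$ divides $(2|D|-s)(2|D|+s)$. Both factors are positive and less than $4|D|$, a contradiction.
\end{proof}

\section{Complex Discriminants Are Almost Always Attained}

\noindent
In this section we prove Theorem \ref{CRITERION}.

\subsection{Reduction to the supersingular places}
Call $D$ \textbf{exceptional} if it is complex for $X$ and $\lambda_p(t)=0$ for all $t\in\JJ_D$ and all primes $p\notin\Sigma$. For a nonzero integer $m$, put
\[ g(m)\coloneqq\sum_{p\in\Sigma,\ p\mid m}\log p. \]
By (\ref{ELKIES}) we have
\begin{equation}
\label{GMEAN}
\sum_{1\le m\le M}g(m)\ll M.
\end{equation}

Let $p\in\Sigma$ and $t\in\JJ_D$. Then $\lambda_p(t)\le(n_p(t)+c_p+1)\log p$. If $p\notin S$ and $p\nmid D$, then $c_p=0$ and $p$ is unramified in $\Q(t)$, so $\lambda_p(t)=n_p(t)\log p$. After increasing $C$, Proposition \ref{HEIGHT} therefore shows that every exceptional $D$ satisfies
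\begin{equation}
\label{KEY}
\big(c\log|D|-C-g(D)\big)\,h_D\ \le\ \sum_{t\in\JJ_D}\lambda_\infty(t)+\sum_{p\in\Sigma}\log p\sum_{t\in\JJ_{D,p}}n_p(t),
\end{equation}
where
\[ \JJ_{D,p}\coloneqq\begin{cases}\JJ_D&p\in S,\\ \{t\in\JJ_D:\sqrt D\in\Q_p(t)\}&p\notin S.\end{cases} \]
The restriction to $\JJ_{D,p}$ is used through the following lemma.

\begin{lemma}
\label{PAIRS}
Let $p\in\Sigma\setminus S$, and let $t\in\JJ_{D,p}$ satisfy $n_p(t)\ge1$. Then there is $u\in\JJ_D$ with $u\ne t$ and $n_p(u)=n_p(t)$.
\end{lemma}
\begin{proof}
The reduction of $t$ is supersingular, so $\sqrt D\notin\Q_p$ by Theorem \ref{DEURING}a). Hence $t\notin\Q_p$. Take $u$ to be another conjugate of $t$ over $\Q_p$. Since $j_E\in\Q_p$, we have $\ord_p(u-j_E)=\ord_p(t-j_E)$.
\end{proof}

\subsection{Proof of Theorem \ref{CRITERION}a)}
By dyadic decomposition it suffices to count the $f\in(T/2,T]$, with $T$ large, for which $D=f^2D_K$ is complex but not attained.

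Step 1: We first discard those $f$ for which $D$ is not exceptional. For such an $f$ there are $p\notin\Sigma$ and $t\in\JJ_D$ with $\lambda_p(t)>0$. Since $t$ is an algebraic integer, $j_E$ is $p$-integral, and its reduction is ordinary. By Theorem \ref{DEURING}a), the corresponding endomorphism ring is an order in $K$. If $f_p$ denotes its conductor, then $f=f_pp^k$ for some $k\ge0$.

If $k=0$ and $p\notin S$, then $D$ would be attained. So $k\ge1$ or $p\in S$. Since $f_p$ depends only on $p$, the number of such $f$ is at most $\#S$ plus the number of prime powers up to $T$. This is $O(T/\log T)$.

Step 2: Next we discard those $f$ with $g(f)>c\log T$. By (\ref{GMEAN}) there are $O(T/\log T)$ of them. For each $v\in S\cup\{\infty\}$ we also choose $t_v\in\JJ(K,T)$ maximizing $\lambda_v$, and discard its conductor.

Let $\BB$ be the set of discriminants that remain. For $D\in\BB$ we have $\log|D|\ge2\log T-O(1)$ and $g(D)\le c\log T+O(1)$. So the left side of (\ref{KEY}) is $\gg h_D\log T$.

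Step 3: We sum the right side of (\ref{KEY}) over $D\in\BB$. By Proposition \ref{ARCH}, the archimedean terms contribute $O(T^2)$.

Let $p\in\Sigma$ and $n\ge1$, and suppose that $n_p(t)\ge n$ for some $t\in\JJ_{D,p}$ with $D\in\BB$. Then the set in Proposition \ref{FIXEDK} has a second element. If $p\in S$ this is $t_p$, and if $p\notin S$ it is provided by Lemma \ref{PAIRS}. So in every case the number of such $t$ is $O(T^2/p^{2n-1})$. By (\ref{ELKIES}), the finite places contribute
\[ \ll T^2\sum_{p\in\Sigma}\sum_{n\ge1}\frac{\log p}{p^{2n-1}}\ll T^2. \]
Thus $\sum_{D\in\BB}h_D\ll T^2/\log T$, and (\ref{HLOW}) gives $\#\BB\ll T\log\log T/\log T$. \qed

\subsection{Proof of Theorem \ref{CRITERION}b)}
Let $Y$ be large. It suffices to count the fundamental $D$ with $\sqrt Y\le|D|\le Y$ that are complex but not attained.

Step 1: Suppose that $D$ is not exceptional. As above, there is a prime $p$ at which $j_E$ has ordinary reduction, now with endomorphism ring $\OO(D)$. Since $D$ is not attained, $p\in S$. We discard these at most $\#S$ discriminants. We also discard the $O(Y/\log Y)$ discriminants with $g(D)>\frac c4\log Y$.

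Finally, for $v=\infty$ and for each $v=p\in\Sigma$ with $p<4Y$, choose $t_v\in\JJ^*(Y)$ maximizing $\lambda_v$, and discard its discriminant. By (\ref{ELKIES}) this removes $O(Y^{3/4})$ more. Let $\BB$ be the set that remains. For $D\in\BB$, the left side of (\ref{KEY}) is $\gg h_D\log Y$.

Step 2: We sum the right side of (\ref{KEY}) over $D\in\BB$. The archimedean terms contribute $O(Y^{3/2})$ by Proposition \ref{ARCH}. The primes $p\ge4Y$ lie outside $S$, and they contribute nothing by Lemma \ref{PAIRS} and Proposition \ref{FUND}b).

Let $p\in\Sigma$ with $p<4Y$, and suppose that $n_p(t)\ge n$ for some $t\in\JJ_D$ with $D\in\BB$. Then the set in Proposition \ref{FUND}a) contains both $t$ and $t_p$, which have different discriminants. So the bound of that proposition applies. Summing over $n$ and $p$ and using (\ref{ELKIES}), we find that the finite places contribute
\[ \ll\sum_{p\in\Sigma,\ p<4Y}\left(\frac{Y}{\sqrt p}+\frac{Y^{3/2}}{p}\right)\log p\ll Y^{5/4}\log Y+Y^{3/2}. \]

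Step 3: We have shown that $\sum_{D\in\BB}h_D\ll Y^{3/2}/\log Y$. So for each $\epsilon>0$, the number of $D\in\BB$ with $h_D\ge\epsilon\sqrt Y$ is $O(\epsilon^{-1}Y/\log Y)$. By (\ref{HLOW2}), it follows that $\#\BB=o(Y)$. \qed

\section{Reality of CM Points on Covers}

\noindent
We now produce complex discriminants. Since $[K(f):\Q(f)]=2$, it is enough to find a point above $j_D$ that is defined over $K(f)$ and is not real. Throughout this section $D=f^2D_K<-4$, and $A$ is an elliptic curve over $\Q(f)$ with $A(\C)\cong\C/\OO(D)$. We use the following standard facts.
\begin{itemize}
\item The module $A[N]$ is free of rank one over $\OO(D)/N\OO(D)$. The absolute Galois group of $K(f)$ acts on it through $(\OO(D)/N\OO(D))^\times$.
\item If $D$ is even, then $\OO(D)$ has a unique ideal $\mathfrak p$ of index $2$. Hence $A[\mathfrak p]$ is generated by a $\Q(f)$-rational point of order $2$.
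\item If $D$ is odd, then $j_D=j(\frac{1+\sqrt D}{2})<0$. If $D$ is even, then $j_D=j(\frac{\sqrt D}2)>1728$.
\item The discriminant of an elliptic curve with $j\ne1728$ is $j-1728$ times a square.
\end{itemize}

\subsection{Matching the $2$-torsion}
Let $X_E(2)$ be the twist of $X(2)$ that parameterizes elliptic curves $E'$ together with a group isomorphism $E'[2]\ra E[2]$. It is unramified over the $j$-line outside $0$, $1728$ and $\infty$. With the point $(E,\operatorname{id})$ it is a pointed cover.

\begin{prop}
\label{TWOTORS}
Suppose that $\Delta_E<0$ and $K=\Q(\sqrt{\Delta_E})$. There is $f_0\in\Z^+$ such that $f^2D_K$ is complex for $X_E(2)$ whenever $2f_0\mid f$.
\end{prop}
\begin{proof}
The field $\Q(E[2])$ is either $K$ or an $S_3$-extension of $\Q$ containing $K$. By Theorem \ref{RCF}a), it lies in some $K(f_0)$. Let $2f_0\mid f$. The absolute Galois group of $\Q(f)$ acts on $E[2]$ through $\Gal(K(f)/\Q(f))$. Since $\Delta_E<0$, complex conjugation moves some point $z\in E[2]$.

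As $D$ is even, $A$ has a $\Q(f)$-rational point $w$ of order $2$. Choose an isomorphism $\gamma:A[2]\ra E[2]$ with $\gamma(w)=z$. The fiber of $X_E(2)$ over $j_D$ is the Galois set of all isomorphisms $A[2]\ra E[2]$. An element of $\Gal(\Qb/\Q(f))$ that fixes $\gamma$ must fix $z$, and so it is trivial on $K(f)$. Hence the residue field of the point $(A,\gamma)$ contains $K$.
\end{proof}

\subsection{Cube roots}
Let $X_3\coloneqq\PP^1$, with $\pi(s)=j_Es^3$ and $P=1$. This is a twist of the cover defined by Weber's function $\gamma_2=j^{1/3}$.

\begin{prop}
\label{CUBE}
Suppose that $j_E$ is not a cube in $\Q_3$. Then the set of $f$ such that $-3f^2$ is complex for $X_3$ has positive lower density.
\end{prop}
\begin{proof}
Let $K=\Q(\sqrt{-3})$. If $j_D/j_E$ is a cube in $K(f)$, then all three of its cube roots lie in $K(f)$, and two of them are not real. So in that case $D$ is complex.

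Step 1: The field $L\coloneqq K(j_E^{1/3})$ is an $S_3$-extension of $\Q$. By Theorem \ref{RCF}a), we have $L\subset K(3^{k_0}m_0)$ for some $k_0\ge0$ and some $m_0$ prime to $3$. The cubic extension $\Q_3(j_E^{1/3})/\Q_3$ is not Galois, so it is totally ramified. Hence $L/K$ is ramified above $3$.

Let $m>1$ be a multiple of $m_0$ that is prime to $3$. Then $L\not\subset K(m)$ and $L\subset K(3^{k_0}m)$. So there is $k$ with $0\le k<k_0$ such that $f\coloneqq3^km$ satisfies $L\not\subset K(f)$ and $L\subset K(3f)$.

Step 2: Put $D=-3f^2$. By (\ref{CLASSNO}) we have $[K(3f):K(f)]=3$. Step 1 and Theorem \ref{RCF}c) now give
\[ K(f)(j_E^{1/3})=K(3f)=K(f)(j_D^{1/3}). \]
By Kummer theory, either $j_D/j_E$ or $j_Dj_E$ is a cube in $K(f)$. In the first case $D$ is complex.

Step 3: Suppose that $j_Dj_E$ is a cube in $K(f)$. The kernel of the $2$-isogeny $\C/\OO(4D)\ra\C/\OO(D)$ is an $\OO(4D)$-module of order $2$, so it is the $\Q(2f)$-rational subgroup described at the start of this section. The usual parameterization of $X_0(2)$ therefore gives $u\in\Q(2f)^\times$ with
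\[ j_{4D}=\frac{(u+256)^3}{u^2},\qquad j_D=\frac{(u+16)^3}{u}. \]
Thus $j_Dj_{4D}$ is a cube in $K(2f)$. So $j_{4D}/j_E$ is also a cube there, and $4D$ is complex.

Each $m$ therefore yields a suitable conductor of the form $3^km$ or $2\cdot3^km$, with $k<k_0$. A given conductor arises from at most two values of $m$, and the result follows.
\end{proof}

\subsection{Square roots}
Let $X_2\coloneqq\PP^1$, with $\pi(s)=1728+(j_E-1728)s^2$ and $P=1$. This is a twist of the cover defined by Weber's function $\gamma_3=(j-1728)^{1/2}$. Let $\delta$ be the squarefree integer with $\Delta_E\in\delta\Q^{\times2}$. The next result exploits the fact that $\sqrt\delta$ lies both in $\Q(E[2])$ and in a cyclotomic field, whose effect on Galois images was observed by Serre \cite[\S 5.5]{Se}.

\begin{prop}
\label{SQUARE}
The discriminant $D$ is complex for $X_2$ in each of the following cases.
\begin{itemize}
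\item[a)] $\delta>0$, $\delta\equiv1\pmod4$, and $D$ is an odd multiple of $\delta$.
\item[b)] $\delta<0$ and $\sqrt\delta\in K(2f)\setminus K(f)$.
\end{itemize}
\end{prop}
\begin{proof}
It suffices to show that the real number $(j_D-1728)/\delta$ is negative and is a square in $K(f)$.

a) It is negative because $D$ is odd. The group $(\OO(D)/2\OO(D))^\times$ has odd order, so over $K(f)$ the Galois group acts on the nonzero points of $A[2]$ by even permutations. Hence $j_D-1728$ is a square in $K(f)$. By Lemma \ref{GENUS}, so is $\delta$.

b) By (\ref{CLASSNO}), the degree $[K(2f):K(f)]$ is $2$ if $D$ is even, and is $1$ or $3$ if $D$ is odd. So the hypothesis forces $D$ to be even, and $K(2f)=K(f)(\sqrt\delta)$. In particular $(j_D-1728)/\delta<0$. By Theorem \ref{RCF}b), the quadratic extension $K(2f)/K(f)$ is the $2$-division field of $A$. It is therefore generated by $\sqrt{j_D-1728}$, and Kummer theory completes the proof.
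\end{proof}

\subsection{Cyclic isogenies}
If $E$ has a rational cyclic $N$-isogeny, then $X_0(N)$ is a pointed cover. Clark \cite[\S\S 4, 5, 7]{Cl} determines the residue fields of CM points on these curves from the action of complex conjugation on isogeny volcanoes. The two facts we need are special cases of that description. We include short proofs, which also cover $D_K\in\{-3,-4\}$.

\begin{prop}
\label{ISOG}
Let $\ell$ be a prime.
\begin{itemize}
\item[a)] If $\ell$ splits in $K$ and $\ell\nmid f$, then $D$ is complex for $X_0(\ell)$.
\item[b)] If $\ell$ is odd and $\ell\mid f$, then $D$ is complex for $X_0(\ell^2)$.
\end{itemize}
\end{prop}
\begin{proof}
Since $D<-4$, the fiber of $X_0(N)$ over $j_D$ is the set of cyclic subgroups of $A$ of order $N$. Those that are stable under $\OO(D)$ are defined over $K(f)$.

a) Write $\ell\OO(D)=\mathfrak l\,\overline{\mathfrak l}$. The subgroups $A[\mathfrak l]$ and $A[\overline{\mathfrak l}]$ are distinct, and complex conjugation interchanges them.

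b) Here $\OO(D)/\ell^2\OO(D)\cong(\Z/\ell^2\Z)[\theta]/(\theta^2)$, and we identify $A[\ell^2]$ with this ring. For $0\le k<\ell$, the elements $\theta+k\ell$ generate distinct cyclic subgroups of order $\ell^2$. Each is stable under $\OO(D)$, since $\theta(\theta+k\ell)=k\ell(\theta+k\ell)$. Complex conjugation acts on $A[\ell^2]$ diagonalizably with eigenvalues $1$ and $-1$, so it preserves exactly two cyclic subgroups of order $\ell^2$. As $\ell\ge3$, one of our subgroups is not real.
\end{proof}

\subsection{Proof of Theorem \ref{MAIN1}}
By Theorem \ref{CRITERION}a) and Lemma \ref{TOPRIMES}a), it suffices to find a pointed cover for which the conductors $f$ with $f^2D_K$ complex have positive lower density.

Parts a) and b) follow from Propositions \ref{TWOTORS} and \ref{CUBE}.

In part c), we have $\delta\equiv1\pmod4$ and $D_K$ is odd. Proposition \ref{SQUARE}a) applies to every odd multiple $f>1$ of $\delta$.

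In part d), the field $L\coloneqq K(\sqrt\delta)$ is biquadratic, and its two quadratic subfields other than $K$ are ramified at $2$. So the inertia group at $2$ contains $\Gal(L/K)$, and $L/K$ is ramified above $2$. By Theorem \ref{RCF}a), we have $L\subset K(2^{k_0}m_0)$ for some $k_0\ge0$ and some odd $m_0$. Let $m>1$ be an odd multiple of $m_0$. Then $L\not\subset K(m)$, so for some $k<k_0$ the conductor $f=2^km$ satisfies the hypothesis of Proposition \ref{SQUARE}b). These conductors have positive lower density.

Part e) follows from Proposition \ref{ISOG}a). Part f) follows from Proposition \ref{ISOG}b), since $\pi_{E,K}$ is unchanged by a $\Q$-isogeny. \qed

\subsection{Proof of Theorem \ref{MAIN2}}
By Theorem \ref{CRITERION}b) and Lemma \ref{TOPRIMES}b), it suffices to find a pointed cover for which the complex fundamental discriminants have positive lower density. Each family below is defined by congruence conditions on a squarefree integer and has positive density.

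In case (i), apply Proposition \ref{SQUARE}a) to the odd fundamental discriminants divisible by $\delta$.

In case (ii), either $\delta\equiv3\pmod4$ or $\delta$ is even. Let $d$ be the odd part of $|\delta|$. Consider the fundamental discriminants $D=-8dm$, where $m\equiv3\pmod4$ is positive, squarefree and prime to $d$. We claim that $-\delta$ is a square in $K(1)$. If $\delta$ is odd, then $-\delta=d\equiv1\pmod4$ and Lemma \ref{GENUS} applies. If $\delta$ is even, then $-\delta=2d$ equals $D\cdot(-m)$ up to a square, and Lemma \ref{GENUS} applies to $-m$.

All three quadratic subfields of $K(\sqrt{-1})$ are ramified at $2$, so $K(\sqrt{-1})/K$ is ramified and $\sqrt{-1}\notin K(1)$. On the other hand, $\sqrt{-1}\in K(2)$ by Lemma \ref{GENUS}. Hence $\sqrt\delta\in K(2)\setminus K(1)$, and Proposition \ref{SQUARE}b) applies.

In case (iii), let $\ell$ be the degree of the isogeny. Apply Proposition \ref{ISOG}a) to the discriminants of the fields in which $\ell$ splits. \qed

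\end{document}
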